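\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf Breathers of long period characterize the sine-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study breathers, that is, time-periodic and spatially localized solutions, of the Klein-Gordon equation
$$u_{tt}-u_{xx}+g(u)=0,\qquad x\in\R,$$
where $g$ is smooth and odd. The sine-Gordon equation has a breather of every period $T>2\pi$, and this family is known to be rigid under infinitesimal analytic deformations of the nonlinearity. We prove global rigidity. Firstly, if the potential has no zero of infinite order and there is a bounded sequence of bell-shaped breathers with periods tending to infinity, then $g(u)=\beta^{-1}\sin\beta u$ on their range. Secondly, for analytic potentials with kinks, the same conclusion holds without any shape assumption if an analytic family of breathers joins short periods to infinite period with energy below that of four kinks. Finally, for every odd analytic $g$ which is $C^3$-close to the sine and is not a rescaled sine, only finitely many sine-Gordon breathers survive in a given compact range of short periods. The proofs show that such breathers force the kink to be reflectionless.
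\end{abstract}

\section{Introduction}

This paper is concerned with the nonlinear Klein-Gordon equation
\begin{subequations}\label{P}
\begin{equation}
u_{tt}-u_{xx}+g(u)=0,\qquad (t,x)\in\R^2,
\end{equation}
together with the conditions in time
\begin{equation}
u(t+T,x)=u(t,x),\qquad u(-t,x)=-u(t,x),
\end{equation}
and the decay condition in space
\begin{equation}
\sup_t\,(|u|+|u_t|+|u_x|)\to0\quad\text{as }|x|\to\infty .
\end{equation}
\end{subequations}
We always assume that
$$g\in C^\infty(\R)\ \text{ is odd},\qquad g'(0)=1,$$
and we write $G(u)=\int_0^ug$. A nonzero $C^2$ solution of \eqref{P} is called a \emph{breather}. Periods below $2\pi$ are impossible by a theorem of Coron \cite{Co}. We take $T>2\pi$ and put
$$\omega=2\pi/T,\qquad m=\sqrt{1-\omega^2}.$$

On a bounded interval, periodic solutions exist for wide classes of nonlinearities. This goes back to Rabinowitz \cite{Ra}, and it was extended to linearly coupled Klein-Gordon systems by Chen, Zhang, Chang and Zhao \cite{CZCZ}. On the line, energy can be radiated to infinity, and periodic solutions are expected to be exceptional. Nevertheless, the sine-Gordon equation, $g(u)=\sin u$, has the breather
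\begin{equation}\label{B}
B_T(t,x)=4\arctan\Big(\frac m\omega\,\frac{\sin\omega t}{\cosh mx}\Big)
\end{equation}
for every $T>2\pi$. It is an old problem to decide to what extent breathers single out this equation; see Brezis \cite{Br} and Weinstein \cite{We}.

Weinstein \cite{We} constructed periodic solutions which decay at one end of the line. For entire $g$, Kichenassamy \cite{Ki} represented such solutions by convergent series of exponentials, and distinguished the sine through the poles of their coefficients at complex values of $m$. The results closest to ours are those of Birnir, McKean and Weinstein \cite{BMW} and Denzler \cite{De1,De2}. They consider $g=\sin u+\varepsilon\Delta(u)+O(\varepsilon^2)$ with $\Delta$ analytic. By expanding in $\varepsilon$, they show that the family \eqref{B} can persist only for trivial $\Delta$; see also \cite{De3} for single breathers. Mandel \cite{Ma} proved that \eqref{B} is the only breather of a certain separated form. For small amplitudes, the formal nonexistence argument of Segur and Kruskal \cite{SK} was made rigorous, for generic odd analytic $g$, by Gomide, Guardia, Seara and Zeng \cite{GGSZ}.

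Here we characterize the sine-Gordon equation by qualitative properties of real breathers. We obtain three results:
\begin{itemize}
\item global rigidity among smooth nonlinearities, from a sequence of bell-shaped breathers;
\item global rigidity among analytic nonlinearities, from a family of breathers of arbitrary shape;
\item finiteness of the set of surviving breathers in a whole neighborhood of the sine.
\end{itemize}
The first two need neither closeness to the sine nor genericity.

\medskip
\noindent{\bf (a) Global rigidity}
\medskip

We call a breather \emph{bell-shaped} if it is even in $x$ and $u_x\le0$ for $x\ge0$, $0<t<T/2$. Every $B_T$ is bell-shaped and satisfies $|B_T|<2\pi$.

\begin{thm}\label{T1}
Assume that $G$ has no zero of infinite order. Suppose that \eqref{P} has bell-shaped breathers $u_j$ with periods $T_j\to\infty$ and $\sup_j\|u_j\|_{L^\infty}<\infty$. Then there is $\beta>0$ such that
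\begin{equation}\label{sine}
g(u)=\beta^{-1}\sin\beta u\qquad\text{for }|u|\le2\pi/\beta,
\end{equation}
and $u_j=\beta^{-1}B_{T_j}$. If $G$ has a positive zero, the uniform bound on $u_j$ is not needed.
\end{thm}

For real-analytic $g$, the assumption on the zeros is automatic and \eqref{sine} holds on $\R$. For smooth $g$, nothing can be said outside the interval in \eqref{sine}, since the breathers never leave it.

In the next result the shape is free. An \emph{analytic family} is a family of breathers $u_T$ of period $T$ such that $u_T(t,x)$ is real-analytic in $(T,t,x)$ and $\sup_t|u_T|\to0$ as $|x|\to\infty$, locally uniformly in $T$. The energy is
$$E(u)=\int_\R\big(\tfrac12u_t^2+\tfrac12u_x^2+G(u)\big)\,dx .$$

\begin{thm}\label{T2}
Assume that $G\ge0$ and that $G$ has a first positive zero $a$. Let $M=\int_0^a\sqrt{2G}$ be the energy of the kink. Then \eqref{sine} holds in each of the following cases.
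\begin{itemize}
\item[\rm(i)] There are breathers $u_j$ with $T_j\to\infty$ and $\sup_jE(u_j)<4M$, and each $u_j$ is $O(e^{-m_j|x|})$, where $m_j=m(T_j)$.
\item[\rm(ii)] $g$ is real-analytic, and there is an analytic family $(u_T)_{T>T_0}$ with $2\pi\le T_0<4\pi$ and $\liminf_{T\to\infty}E(u_T)<4M$.
\end{itemize}
\end{thm}

For comparison, $E(B_T)=2Mm<2M$.

\medskip
\noindent{\bf (b) Finiteness near the sine-Gordon equation}
\medskip

Near the sine, no assumption on long periods is needed.

\begin{thm}\label{T3}
For every compact interval $J\subset(2\pi,4\pi)$ there is $\delta>0$ with the following property. Let $g$ be real-analytic on $(-8,8)$, with $\|g-\sin\|_{C^3(-8,8)}<\delta$. If for infinitely many $T\in J$ there is a breather $u$ of period $T$ with $\|u-B_T\|_{L^\infty}<\delta$, then $g(u)=\beta^{-1}\sin\beta u$ on $(-8,8)$ for some $\beta>0$.
\end{thm}

For odd nonlinearities, this turns the perturbative rigidity of \cite{BMW,De1} into a statement about each individual $g$ in a $C^3$-neighborhood. The size of the neighborhood does not depend on any complex extension of $g$.

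\begin{rmk}
(i) Consider, on the line, the linearly coupled system
$$u_{tt}-u_{xx}+\sin u+\varepsilon v=0,\qquad v_{tt}-v_{xx}+\sin v+\varepsilon u=0,$$
which has the form studied in \cite{CZCZ}. After rescaling $(t,x)$, its solutions with $v=\pm u$ solve \eqref{P} with $g=(\sin u\pm\varepsilon u)/(1\pm\varepsilon)$. By Theorem \ref{T3}, for each small $\varepsilon\ne0$, only finitely many of the breathers $(B_T,\pm B_T)$, $T\in J$, survive within this symmetry class.

(ii) We make no claim about isolated breathers or about nonlinearities which are not odd. Far from the sine, we do not exclude a family which degenerates at a finite period.
\end{rmk}

Two difficulties arise when $g$ is not close to the sine.

1) There is no explicit solution around which to linearize, so the Melnikov integrals of \cite{BMW,De1} are not available.

2) A breather of long period consists of a kink and an antikink which collide twice per period, and the collision is not perturbative.

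We avoid the collision altogether. Our strategy has three steps.

{\sc Step 1.} We show that the tail of the breather is generated by its first harmonic alone. For $T<4\pi$ this expresses the absence of radiation in the higher harmonics, and it is carried to long periods by analytic continuation. For bell-shaped breathers it follows from positivity.

{\sc Step 2.} We take $x$ as the evolution variable, as in \cite{Co,We}. Starting from the tail, we expand the breather to all orders, across the kink and beyond the axis of symmetry.

{\sc Step 3.} The first correction in this expansion is given by a Jost solution of the operator linearized at the kink. Its reflected part contains a non-integer power, which is incompatible with the symmetry of the breather. Hence the kink is reflectionless, and for odd $g$ this leaves only the sine.

Sect.~2 contains Step 1 and the basic estimates. Steps 2 and 3 are carried out in Sect.~3 and Sect.~4. We prove Theorems \ref{T1} and \ref{T2} in Sect.~5, and Theorem \ref{T3} in Sect.~6.

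\section{The framework}

We use the notation
$$P=\partial_x^2-\partial_t^2,\quad N(u)=g(u)-u,\quad s(t)=\frac{\sin\omega t}{\omega},\quad q=s(t)e^{mx},\quad \rho=e^{2mx},$$
and $\langle q\rangle=(1+q^2)^{1/2}$. The equation reads $Pu=g(u)$, and $N(u)=O(u^3)$. By uniqueness for the Cauchy problem in $x$, two solutions which agree near $x=-\infty$ agree everywhere.

\subsection{The tail of a breather}

Let $m_n=\sqrt{1-n^2\omega^2}$, which may be imaginary. For $f=\sum_{n\ge1}f_n(x)\sin n\omega t$, define
$$(\cG f)_n(x)=\int_{-\infty}^x\frac{\sinh m_n(x-x')}{m_n}\,f_n(x')\,dx' ,$$
so that $(P-1)\cG f=f$. The kernel is $O(n^{-1}e^{m(x-x')})$. By the Cauchy-Schwarz inequality, $\cG$ is therefore bounded on the functions which are $O(e^{\nu x})$, for any $\nu>m$. In the same way, its part with $n\ge2$ is bounded for any $\nu>\Re m_2$.

By contraction, for $A\in\R$ and $m/3<m'\le m$, the equation
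\begin{equation}\label{tail}
U=Aq+\cG N(U)
\end{equation}
has a unique solution $U=O(e^{m'x})$ near $x=-\infty$. It is smooth, as one sees by differentiating in $t$. We denote by $U_\omega$ the solution with $A=1$, continued to the right as far as it exists. Then
$$U_\omega=q+O(e^{3mx}),\qquad U_\omega(t+T/2,x)=-U_\omega(t,x).$$
The other values $A\ne0$ give the translates of $\pm U_\omega$, and $A=0$ gives $U=0$.

We say that a breather has \emph{pure tails} if both $u(t,x)$ and $u(t,-x)$ are $x$-translates of $\pm U_\omega$. After a translation and a change of sign we then have $u=U_\omega$, and we call $u$ \emph{normalized}. Moreover, $u$ is even or odd about some point $x_0$, which we call its \emph{axis}.

\begin{lem}\label{Ltail}
A breather $u$ has pure tails in each of the following cases:
{\rm(a)} $u=O(e^{-m'|x|})$ for all $m'<m$;
{\rm(b)} $T<4\pi$;
{\rm(c)} $u\ge0$ for $0<t<T/2$.
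\end{lem}

\begin{proof}
It suffices to consider $x\to-\infty$. Let $m'<m$ be close to $m$.

(a) The function $u-\cG N(u)$ is annihilated by $P-1$ and is $O(e^{m'x})$. Since $m'>\Re m_n$ for $n\ge2$, it equals $Aq$. Thus $u$ solves \eqref{tail}, and $A\ne0$ because $u\not\equiv0$.

(b) The quantity $\int_0^T(u_x^2+u_t^2-2G(u))\,dt$ does not depend on $x$, so it vanishes. Hence
$$\sum_n\big((u_n')^2+(n^2\omega^2-1)u_n^2\big)=o(1)\sum_nu_n^2 .$$
As $2\omega>1$, this gives $\sup_tu^2\le C\sum n^2u_n^2\le Cu_1^2$. Therefore
\begin{equation}\label{u1}
|u_1''-m^2u_1|\le o(1)|u_1| .
\end{equation}
The maximum principle yields $u_1=O(e^{m'x})$, and (a) applies.

(c) Since $u\ge0$ and $N(u)=o(u)$, we again have \eqref{u1}, so $u_1=O(e^{m'x})$. The inequality $|\sin n\tau|\le n\sin\tau$ on $[0,\pi]$ gives $|u_n|\le nu_1$. Since $u$ is nonnegative, is Lipschitz in $t$, and vanishes at $t=0$ and $t=T/2$, we also have $\sup_t|u|^3\le Cu_1$. So $N(u)=O(e^{m'x})$. As in (a), it follows that $u_n=(\cG N(u))_n$ for $n\ge2$. Hence $u=O(e^{m'x})$, and (a) applies.
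\end{proof}

The series in the next lemma is of the type used in \cite{Ki}.

\begin{lem}\label{Lan}
Let $g$ be real-analytic on $(-b,b)$.
\begin{itemize}
\item[\rm(i)] There is a real-analytic function $\cF(z,\tau,m)=z\sin\tau+O(z^3)$, defined for small $|z|$ locally uniformly in $m\in(0,1)$, such that $U_\omega=\cF(e^{mx}/\omega,\omega t,m)$ near $x=-\infty$.
\item[\rm(ii)] $U_\omega(t,x)$ is real-analytic in $(t,x,\omega)$ near every point such that $|U_\omega|<b$ on the cone
$$\mathcal C(t,x)=\{(t',x'):|t'-t|\le x-x'\}.$$
\end{itemize}
\end{lem}

\begin{proof}
(i) We look for a series $F=z_1+z_2+\sum a_{jk}z_1^jz_2^k$, summed over odd $j+k\ge3$, where $z_{1,2}=\pm e^{mx\pm i\omega t}/(2i\omega)$. The equation becomes
$$\big(m^2(j+k)^2+\omega^2(j-k)^2-1\big)a_{jk}=[N(F)]_{jk}.$$
The bracket has modulus at least $c(j+k)^2$ for $m$ in a complex neighborhood of any compact subset of $(0,1)$. So we obtain $F$ by contraction in the algebra of absolutely convergent power series on a small bidisc. It is symmetric and odd, and has real coefficients. Hence it defines a real solution, odd in $t$, which satisfies \eqref{tail} with $A=1$.

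(ii) We use the standard parameter trick. Cut the cone at $x'=-R$, with $R$ large. By (i), the Cauchy data of $U_\omega(\cdot+h_1,\cdot+h_2)$ on the base of the resulting triangle are analytic in $(h_1,h_2,\omega)$. On the triangle, d'Alembert's formula is an analytic equation in the space of continuous functions. Its linearization is of Volterra type, hence invertible. The analytic implicit function theorem gives the claim.
\end{proof}

\subsection{The static solution}

Let $K$ be the solution of
$$K''=g(K),\qquad K(\xi)\sim e^\xi\quad\text{as }\xi\to-\infty .$$
Then $K'^2=2G(K)$. Put $\phi_0(q)=\operatorname{sgn}(q)K(\log|q|)$. This function is smooth at $q=0$. Indeed, $p(v)=v\sqrt{2G(v)/v^2}$ is smooth and odd near $0$, and $\phi_0$ is the inverse of the map $v\mapsto v\exp\int_0^v(1/p(w)-1/w)\,dw$.

The solution $K$ is bounded exactly when $G$ has a positive zero. In that case, either $K$ increases to the first such zero (a kink), or it turns back there and returns to $0$. We put
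$$a=K(+\infty),\qquad \mu=\sqrt{g'(a)}\ge0,\qquad M=\int_\R K'^2 .$$
For a kink this agrees with the notation of Theorem \ref{T2}. If $\mu>0$, the preceding argument applies at $a$. It shows that $K$ is a smooth function of $e^{-\mu\xi}\in[0,\infty)$, and that
\begin{equation}\label{c0}
K'(\xi)=c_0e^{-\mu\xi}+O(e^{-2\mu\xi}),\qquad c_0\ne0 .
\end{equation}

\subsection{Basic estimates}

We need a smooth version of the Frobenius method. For a function of one variable $y$, write $\theta=y\,d/dy$.

\begin{lem}\label{Lfrob}
Let $W$ be smooth on $\R$ or on $[0,\infty)$, with $W(0)=0$.
\begin{itemize}
\item[\rm(i)] If $\Re p_1,\Re p_2>0$ and $S$ is smooth, then $(\theta+p_1)(\theta+p_2)h=Wh+S$ has a unique smooth solution. It depends holomorphically on $p_1,p_2$ and continuously on $S$.
\item[\rm(ii)] For $z\ne-1,-2,\dots$, the equation $\theta(\theta+z)h=Wh$ has a unique smooth solution with $h(0)=1$. It is meromorphic in $z$, with at most simple poles at the negative integers. If $W$ is even, only even integers can be poles.
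\end{itemize}
The dependence on the parameters is understood in $C^l$ on bounded intervals, for every $l$.
\end{lem}

\begin{proof}
We have $(\theta+p)^{-1}f(y)=\int_0^1r^{p-1}f(ry)\,dr$ and $(\theta+p)^{-1}(y^nf)=y^n(\theta+p+n)^{-1}f$. Since $W/y$ is smooth, the $n$-th term of the Neumann series is $y^n$ times a function whose $C^l$ norm is at most $C_l^{n+1}/(n!)^2$. This gives existence, uniqueness and the dependence on parameters in (i).

In (ii), the $l$-th Taylor coefficient is found from the preceding ones after division by $l(l+z)$. If $W$ is even, only even $l$ occur. Write $h$ as its Taylor polynomial of degree $n-1$ plus $y^nr$, where $n+\Re z>0$, and apply (i) to $r$.
\end{proof}

Let $\cI f(t,x)=\frac12\iint_{\mathcal C(t,x)}f$. D'Alembert's formula gives $z=\cI Pz$, provided that the integral converges and the terms on the base of the cone tend to zero at $-\infty$. The latter holds if $z$ is odd and periodic in $t$ and $z,z_x\to0$. It also holds if $z$ and $z_x$ decay exponentially. Since $\cI e^{\nu x}=\nu^{-2}e^{\nu x}$, we have the following uniqueness principle.

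\smallskip
\noindent{\bf (U)} \emph{Let $z=O(e^{\nu x})$ be continuous and satisfy $|z|\le\cI(\ell|z|)$, where $\ell$ is locally bounded and $\ell\le\ell_0<\nu^2$ near $x=-\infty$. Then $z=0$.}
\smallskip

\noindent Indeed, $z$ vanishes near $-\infty$ by contraction, and then everywhere by Gronwall's inequality.

The next lemma is our main estimate. Its constants do not depend on $\omega$. For $\lambda>0$, set
\begin{equation}\label{Y}
Y=\rho\,\langle q\rangle^{\lambda+2\omega^2-2}.
\end{equation}

\begin{lem}\label{Lcone}
Suppose that $U_\omega$ exists on $\R^2$. Let $v$ be smooth, odd and $T$-periodic in $t$, with $v-q=O(\rho)$ and $v_x\to0$ as $x\to-\infty$. Assume that on $\{Y\le\delta_0\}$,
$$|Pv-g(v)|\le C_0Y^n,\qquad \sup_{|w|\le1}|g'(v+w)|\le\ell<n^2\min(\lambda,2)^2,$$
where $n\ge1$. Then there are $\delta_1,C>0$, depending only on $\lambda,n,\ell,C_0,\delta_0$, such that for $\omega\le\delta_1$,
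$$|U_\omega-v|+|\partial_x(U_\omega-v)|\le CY^n\qquad\text{on }\{Y\le\delta_1\}.$$
\end{lem}

\begin{proof}
Fix $c<\min(\lambda,2)$ with $\ell<(nc)^2$. Since $q_x=mq$ and $|q_t|\le\sqrt\rho$, we have
$$\partial_x\log Y\ge m\min(\lambda,2),\qquad |\partial_t\log Y|\le C\sqrt\rho/\langle q\rangle\le C\sqrt Y .$$
Let $\delta_1$ be small and $Y(t,x)\le\delta_1$. Integrating along segments from $(t,x)$, we find that $Y(t',x')\le Y(t,x)e^{-c(x-x')}$ on $\mathcal C(t,x)$. Thus $\{Y\le\delta_1\}$ contains the cone of each of its points, and on this set
\begin{equation}\label{IY}
|f|\le Y^n\quad\Longrightarrow\quad|\cI f|\le(nc)^{-2}Y^n,\quad|\partial_x\cI f|\le(nc)^{-1}Y^n .
\end{equation}
After decreasing $\delta_1$, we obtain by contraction a solution of
$$w=\cI\big(g(v+w)-Pv\big),\qquad |w|+|w_x|\le CY^n\le1 .$$
Now both $v+w$ and $U_\omega$ solve $u=\cI g(u)$. Their difference is $O(e^{2mx})$, and $4m^2>1=g'(0)$. So they coincide by (U).
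\end{proof}

\section{Asymptotic behavior of the breathers as $T\to\infty$}

In this section $K$ is bounded. We use \eqref{Y} with
$$\lambda=\mu\ \text{ if }\mu>0,\qquad\lambda=\tfrac12\ \text{ if }\mu=0 .$$

\subsection{Expansion to all orders}

We look for $U_\omega$ in the form $\sum_k\rho^k\phi_k(q)$. Since $q_t^2=\rho-\omega^2q^2$ and $q_{tt}=-\omega^2q$, we have
\begin{equation}\label{Pk}
P\big(\rho^k\phi(q)\big)=\rho^k\big[m^2(\theta+2k)^2+\omega^2\theta^2\big]\phi-\rho^{k+1}\phi'' .
\end{equation}
The equation at order zero is $\theta^2\phi_0=g(\phi_0)$, which holds. For $k\ge1$ we need
\begin{equation}\label{phik}
\big[m^2(\theta+2k)^2+\omega^2\theta^2-g'(\phi_0)\big]\phi_k=\phi_{k-1}''+N_k,
\end{equation}
where $N_k$ is the coefficient of $\rho^k$ in the Taylor expansion of $g(\phi_0+\dots+\rho^{k-1}\phi_{k-1})$.

\begin{lem}\label{Lcoef}
For each $k\ge1$ and all small $\omega\ge0$, \eqref{phik} has a smooth odd solution on $\R$, which depends continuously on $\omega$. The functions $\Phi_k(\xi)=e^{2k\xi}\phi_k(e^\xi)$ satisfy
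\begin{equation}\label{Phik}
|\Phi_k|+|\Phi_k'|+|\Phi_k''|\le C_ke^{k(\lambda+2\omega^2)\xi},\qquad\xi\ge0,
\end{equation}
with $C_k$ independent of $\omega$.
\end{lem}

\begin{proof}
The operator in \eqref{phik} is $(\theta+p_+)(\theta+p_-)-W$, where $W=g'(\phi_0)-1$ and
$$p_\pm=2km^2\pm\sqrt{1-4k^2m^2\omega^2}.$$
These numbers are close to $2k\pm1$. So Lemma \ref{Lfrob}(i) gives $\phi_k$ inductively, and $\phi_k$ is odd by uniqueness.

In the variable $\xi$, the equation is
\begin{equation}\label{ODE}
\Phi_k''-4k\omega^2\Phi_k'+\big(4k^2\omega^2-g'(K)\big)\Phi_k=S_k,
\end{equation}
where $\Phi_0=K$ and
$$S_k=(\partial_\xi-2k+2)(\partial_\xi-2k+1)\Phi_{k-1}+e^{2k\xi}N_k .$$
The substitution $\Phi_k=e^{2k\omega^2\xi}\psi$ turns the homogeneous equation into $\psi''=(g'(K)-4k^2m^2\omega^2)\psi$. Its propagator from $\xi'\ge0$ to $\xi\ge\xi'$ is $O(e^{\lambda(\xi-\xi')})$, uniformly for small $\omega$. For $\mu>0$ this holds because $g'(K)-\mu^2$ is integrable at $+\infty$. For $\mu=0$ it holds because $g'(K)\to0$.

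Since $S_1=K''-K'$ is bounded, \eqref{Phik} follows for $k=1$. For $k\ge2$, induction gives $S_k=O(e^{k(\lambda+2\omega^2)\xi})$. This rate exceeds the homogeneous rate $\lambda+2k\omega^2$ by $(k-1)\lambda>0$, so Duhamel's formula gives \eqref{Phik}.
\end{proof}

\begin{prop}\label{Pexp}
For each $n\ge0$ there are $\delta_1,C>0$ such that every normalized breather with $\omega\le\delta_1$ satisfies
\begin{equation}\label{exp}
\Big|\partial_x^i\Big(u-\sum_{k=0}^n\rho^k\phi_k(q)\Big)\Big|\le CY^{n+1}\quad\text{on }\{Y\le\delta_1\},\qquad i=0,1 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{Lcoef}, for $k\ge1$ the term $\rho^k\phi_k(q)$ and its $x$-derivative are $O(Y^k)$, and $\rho^{k+1}\phi_k''=O(Y^{k+1})$. It therefore suffices to treat large $n$. Let $v$ be the sum in \eqref{exp}. By \eqref{Pk}, \eqref{phik} and Taylor's formula, $Pv-g(v)=O(Y^{n+1})$ for $Y\le1$. For small $Y$ we have $|v|\le\sup K+1$. So Lemma \ref{Lcone} applies, with exponent $n+1$ and with $\ell=\max\{|g'(u)|:|u|\le\sup K+2\}$, which does not depend on $n$.
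\end{proof}

\subsection{The first two terms}

Let $u_j$ be normalized breathers with $\omega_j\to0$, and let $x_j$ be their axes. Apply \eqref{exp} with $n=0$ at a time when $s(t)=1$. It shows that $u_j>0$ and $\partial_xu_j>0$ at that time for $x\le-R$, with $R$ independent of $j$. Hence
\begin{equation}\label{low}
x_j>-R\qquad\text{for large }j.
\end{equation}

Let $\Psi$ denote $\Phi_1$ at $\omega=0$. For $t>0$ put
$$\xi=x+\log t,\qquad \zeta=t^{-2}e^{\lambda\xi}=e^{2x+(\lambda-2)\xi}.$$
For $\xi\ge0$ and small $\zeta$, \eqref{exp} with $n=1$ gives
\begin{equation}\label{two}
\partial_x^iu_j=K^{(i)}(\xi)+t^{-2}\Psi^{(i)}(\xi)+O(\zeta^2)+o_j(1),\qquad i=0,1 .
\end{equation}
Here $o_j(1)\to0$ as $j\to\infty$, locally uniformly in $(t,x)$. Whenever we use \eqref{two}, we first fix the range of $(t,x)$ and then take $j$ large.

From $\Psi''-g'(K)\Psi=K''-K'$ we obtain
\begin{equation}\label{wr}
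K'\Psi'-K''\Psi=\tfrac12K'^2-\int_{-\infty}^\xi K'^2\ \longrightarrow\ -M\qquad(\xi\to+\infty).
\end{equation}
If $\mu>0$, then \eqref{c0} and \eqref{wr} give
\begin{equation}\label{Psi}
\Psi\sim-\frac{M}{2\mu c_0}e^{\mu\xi},\qquad\Psi'\sim-\frac M{2c_0}e^{\mu\xi}.
\end{equation}
Hence, as $\xi\to\infty$ and $\zeta\to0$,
\begin{equation}\label{force}
\partial_xu_j=(1+o(1))\,c_0e^{-\mu\xi}-(1+o(1))\,\frac M{2c_0}\,\zeta+o_j(1).
\end{equation}
This is a form of the classical law of attraction between a kink and an antikink; compare \cite{Man}.

\section{The kink is reflectionless}

All three theorems are reduced to the following statement.

\begin{prop}\label{Pcore}
Let $K$ be bounded. Assume either that $K$ is increasing and $\mu<2$, or that $|g'|\le2$. Suppose that there are normalized breathers $u_j$ with $\omega_j\to0$ which are even about their axes $x_j$, and that $(x_j)$ is bounded. Then \eqref{sine} holds.
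\end{prop}

We prove it in three lemmas, under these assumptions. In both cases $\mu<2$, and we may assume that $x_j\to x_*$.

\begin{lem}
We have $\mu=1$.
\end{lem}

\begin{proof}
We use $\partial_xu_j(t,x_j)=0$. On the line $x=x_*$ we have $\zeta=e^{2x_*}e^{(\lambda-2)\xi}$, which tends to $0$ as $\xi\to\infty$. If $\mu>0$, the two terms in \eqref{force} must balance, so $-\mu=\mu-2$. If $\mu=0$, then \eqref{two} gives $K'=O(e^{-3\xi/2})$. This is impossible, because $K'$ is a nonzero solution of $\psi''=g'(K)\psi$ and $g'(K)\to0$.
\end{proof}

Put $V=g'(K)-1$ and $y=e^{-\xi}$. Then $V$ is a smooth even function of $e^\xi$ and a smooth function of $y\ge0$, and it vanishes at both ends of the line. Consider the equation
\begin{equation}\label{jost}
f_{\xi\xi}+2\gamma f_\xi=Vf ,
\end{equation}
which says that $\psi=e^{\gamma\xi}f$ solves $-\psi''+V\psi=-\gamma^2\psi$.

Let $f(\xi,\gamma)$ be the solution given by Lemma \ref{Lfrob}(ii) in the variable $e^\xi$, with $z=2\gamma$. Since $V$ is even in that variable,
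\begin{equation}\label{poles}
f\ \text{is meromorphic in $\gamma\in\mathbb C$, with at most simple poles at }-1,-2,\dots
\end{equation}
Let $h(y,z)$ be the solution given by the same lemma in the variable $y$. Then $h(y,-2\gamma)$ and $y^{2\gamma}h(y,2\gamma)$ solve \eqref{jost}, and they are independent for $2\gamma\notin\mathbb Z$. Hence
\begin{equation}\label{AB}
f(\xi,\gamma)=\sA(\gamma)\,h(y,-2\gamma)+\sB(\gamma)\,y^{2\gamma}h(y,2\gamma),
\end{equation}
where $\sA$ and $\sB$ are quotients of Wronskians, and so are meromorphic on $\mathbb C$. For imaginary $\gamma$, the ratio $\sB/\sA$ is the reflection coefficient of $V$.

We recall two standard facts \cite{DT}. They follow from the Volterra equation
$$f=1+\int_{-\infty}^\xi\frac{1-e^{-2\gamma(\xi-\xi')}}{2\gamma}\,Vf\,d\xi',$$
its counterpart at $+\infty$, and the formula $\sA=1+(2\gamma)^{-1}\int_\R Vf$.
\begin{itemize}
\item[(J1)] $f(\xi,\gamma)$, $h(y,2\gamma)$ and $\sA(\gamma)$ tend to $1$ as $|\gamma|\to\infty$ in $\Re\gamma\ge0$.
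\item[(J2)] $\sA$ is holomorphic in $\Re\gamma>0$. It vanishes there only if $-\gamma^2$ is an eigenvalue of $-\partial_\xi^2+V$.
\end{itemize}

\begin{lem}\label{Lrefl}
The function $\sB$ vanishes identically.
\end{lem}

\begin{proof}
Fix $n\ge4$. We drop the index $j$, and constants may depend on $n$ but not on $j$. Put
$$\gamma=1-2\omega^2,\qquad r=e^{mx_j},\qquad d=\omega/r .$$
Then $r$ is bounded above and below, so $d$ is comparable to $\omega$.

\emph{Step 1. The first correction is given by a Jost solution.}
By \eqref{ODE} with $k=1$, the function $K'+4\omega^2\Phi_1$ is annihilated by $\partial_\xi^2-4\omega^2\partial_\xi+4\omega^2-g'(K)$. Its product with $e^{-\xi}$ therefore solves \eqref{jost}. This product is smooth in $e^\xi$ and tends to $1$ at $-\infty$. Hence
\begin{equation}\label{fphi}
f(\xi,\gamma)=yK'(\xi)+4\omega^2y^{-1}\phi_1(1/y).
\end{equation}

\emph{Step 2. Use of the symmetry.}
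Given $y,y_*\in[d,2d]$, choose $(t,x)$ with
$$s(t)=\frac1{r\sqrt{yy_*}}\le\frac1\omega,\qquad e^{mx}=r\sqrt{y_*/y}.$$
At this point $q=1/y$, $\rho=r^2y_*/y$ and $Y\le Cd$. Exchanging $y$ and $y_*$ keeps $t$ fixed and reflects $x$ about $x_j$. Put $A_k(y)=r^{2k}y^{-k}\phi_k(1/y)$. Since $u$ is even about $x_j$, \eqref{exp} gives
\begin{equation}\label{sym}
\sum_{k=0}^ny_*^kA_k(y)=\sum_{k=0}^ny^kA_k(y_*)+O(d^{n+1}).
\end{equation}
The left side is a polynomial of degree at most $n$ in $y_*$. Its linear coefficient is a combination of its values at $y_*=d(1+l/n)$, $0\le l\le n$, with weights $O(1/d)$ which do not depend on $y$. Therefore
\begin{equation}\label{poly}
A_1(y)=\text{(a polynomial in $y$ of degree at most $n$)}+O(d^n)\qquad\text{on }[d,2d].
\end{equation}

\emph{Step 3. Isolation of the reflected wave.}
Let $D$ be the finite difference of order $n+1$ with equally spaced nodes from $d$ to $2d$. It annihilates polynomials of degree at most $n$. For a real function $F$ we have
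$$DF=\Big(\frac d{n+1}\Big)^{n+1}F^{(n+1)}(\bar y)\qquad\text{for some }\bar y\in[d,2d].$$
Since $yK'$ is a fixed smooth function of $y$, \eqref{fphi} and \eqref{poly} give $Df=O(d^{n+1})$. The function $h(\cdot,z)$ has at most a simple pole at $z=-2$, and $2-2\gamma=4\omega^2$. With (J2), this gives
$$D\big[\sA(\gamma)h(y,-2\gamma)\big]=O(d^{n-1}).$$

For the last term in \eqref{AB}, write
$$F(y):=y^{2\gamma}h(y,2\gamma)=\sum_{l=0}^{n-2}b_ly^{2\gamma+l}+y^{2\gamma+n-1}\tilde h(y).$$
Here $b_0=1$, the $b_l$ are bounded, and $\tilde h$ is bounded in $C^{n+1}[0,1]$. After $n+1$ differentiations, every term of the sum contains the factor $2\gamma-2=-4\omega^2$. The derivative of the remainder is bounded, since $y^{-4\omega^2}\to1$ on $[d,2d]$. Hence
$$|F^{(n+1)}|\ge c\,\omega^2d^{1-n}-C\ge c'd^{3-n}\quad\text{on }[d,2d],\qquad\text{and so}\qquad|DF|\ge c''d^4 .$$

Applying $D$ to \eqref{AB}, we conclude that
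$$|\sB(1-2\omega_j^2)|\le C_n\,\omega_j^{\,n-5}\qquad\text{for large }j.$$
Since $n$ is arbitrary and $\sB$ is meromorphic, $\sB\equiv0$.
\end{proof}

The last lemma is a case of the classical description of reflectionless potentials \cite{KM,DT}. The oddness of $g$ enters through \eqref{poles}.

\begin{lem}
The identity \eqref{sine} holds.
\end{lem}

\begin{proof}
For imaginary $\gamma\ne0$, evaluate the Wronskian of $e^{\pm\gamma\xi}f(\xi,\pm\gamma)$ at both ends of the line. Since $\sB=0$, this gives $\sA(\gamma)\sA(-\gamma)=1$. Thus
\begin{equation}\label{left}
f(\xi,-\gamma)=h(y,2\gamma)/\sA(\gamma).
\end{equation}
The operator $-\partial_\xi^2+V$ has no eigenvalue $\le-4$. Indeed, if $K$ is increasing, then $K'>0$ is its ground state, with eigenvalue $-1$. If $|g'|\le2$, then $V\ge-3$.

By (J2) and \eqref{left}, $f$ therefore has no pole at $-2,-3,\dots$ By (J1) and \eqref{left}, $f\to1$ as $|\gamma|\to\infty$ in $\mathbb C$. Now \eqref{poles} and Liouville's theorem give
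$$f(\xi,\gamma)=1+\frac{b(\xi)}{1+\gamma},\qquad b(-\infty)=b'(-\infty)=0 .$$
Substituting in \eqref{jost}, we get $2b'=V$ and $b''=V(1+b)$. Hence $b'=b(2+b)$. The function $b$ is defined on $\R$, and it is not zero because $K'=e^\xi f(\xi,1)$ is bounded. So $b=-1-\tanh(\xi-\xi_0)$ for some $\xi_0$, and
$$K'=\tfrac12e^{\xi_0}\operatorname{sech}(\xi-\xi_0).$$
With $\beta=4e^{-\xi_0}$, this means $\beta K=4\arctan e^{\xi-\xi_0}$. Thus $g(K)=K''=\beta^{-1}\sin\beta K$, and $K$ ranges over $(0,2\pi/\beta)$. Since $g$ is odd, \eqref{sine} follows.
\end{proof}

This proves Proposition \ref{Pcore}.

\section{Global rigidity}

\subsection{Proof of Theorem \ref{T1}}

A bell-shaped breather is nonnegative for $0<t<T/2$, so it has pure tails by Lemma \ref{Ltail}(c). After a translation, $u_j$ is normalized, is even about $x_j$, and satisfies
\begin{equation}\label{mono}
\partial_xu_j\ge0\qquad\text{for }x\le x_j,\quad0<t<T_j/2 .
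\end{equation}

\emph{Step 1. $K$ is a kink.}
Suppose that $G$ has no positive zero and that $|u_j|\le S$. Change $g$ outside $[-S,S]$ so that $G$ acquires a first positive zero, which is larger than $S$. The $u_j$ are still normalized breathers. Then \eqref{two} gives $\liminf\|u_j\|_{L^\infty}\ge\sup K>S$, a contradiction. So $K$ is bounded.

Given $\xi\ge0$, take $t$ so large that $x=\xi-\log t<-R$. By \eqref{low}, \eqref{two} and \eqref{mono}, we have $K'(\xi)\ge-C_\xi t^{-2}$. Letting $t\to\infty$, we see that $K$ does not turn back. Thus $K$ is a kink.

\emph{Step 2. The axes are bounded if $\mu>0$.}
Here $c_0>0$. For large $\xi$, consider the point $(t,x)$ at which $\zeta=4c_0^2M^{-1}e^{-\mu\xi}$. There $x=(1-\mu)\xi+\text{const}$, and $\partial_xu_j<0$ for large $j$ by \eqref{force}. So \eqref{mono} implies
$$\limsup_jx_j\le(1-\mu)\xi+C\qquad\text{for all large }\xi .$$
Together with \eqref{low}, this shows that $(x_j)$ is bounded and that $\mu\le1$.

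\emph{Step 3. The axes are bounded if $\mu=0$.}
The zero $a$ of $G$ has a finite order $k\ge3$. With $\alpha=2/(k-2)$, we have
$$K'\sim c\,\xi^{-\alpha-1},\qquad K''/K'\sim-(\alpha+1)/\xi,\qquad\xi^2g'(K)\to(\alpha+1)(\alpha+2).$$
By \eqref{wr}, both $\Psi$ and $\Psi'$ are negative for large $\xi$. Fix $\sigma\in(2,2+\alpha)$. Fix $\varepsilon>0$ such that, on $[a-\varepsilon,a)$, $g$ is negative and $g'$ is positive and decreasing.

Suppose that $x_j\to\infty$ along a subsequence. We choose $R_1$ large, then $L$ large, and then $j$ large. Put $X=x+\log L$, and let
$$\mathcal T=\{(t,x):\ X\ge R_1,\ |t-L|+X-R_1\le L/2\}.$$
On $\mathcal T$ we have $|\log q-X|\le1$. Let $w=\phi_0(q)-u_j$. By \eqref{two}, on the base $X=R_1$ we have $u_j>a-\varepsilon$ and $w,w_x\ge cL^{-2}$, with $c>0$ independent of $L$. By \eqref{mono}, it follows that $u_j>a-\varepsilon$, and hence $w<\varepsilon$, on all of $\mathcal T$.

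Since $q^2\phi_0''=K''-K'<0$ on $\mathcal T$, \eqref{Pk} shows that wherever $w\ge0$,
$$Pw\ge g(\phi_0)-g(u_j)\ge g'(\phi_0)\,w\ge\sigma(\sigma-1)X^{-2}w .$$
Put $z=w-c'L^{-2}X^\sigma$, where $c'>0$ is independent of $L$ and so small that $z,z_x>0$ on the base. Then $Pz\ge0$ wherever $z\ge0$. By d'Alembert's formula, $z$ has no first zero, so $z>0$ on $\mathcal T$. At the vertex this gives $\varepsilon>c'L^{-2}(L/2)^\sigma$, which is false for large $L$. Thus $(x_j)$ is bounded.

\emph{Step 4. Conclusion.}
Proposition \ref{Pcore} now gives \eqref{sine}. So $\beta^{-1}B_{T_j}$ is also a bell-shaped breather of \eqref{P}. Both it and the original $u_j$ are translates of $U_{\omega_j}$ which are even in $x$, so they coincide.\qed

\subsection{Proof of Theorem \ref{T2}}

\emph{Step 1. Reduction of {\rm(ii)} to {\rm(i)}.}
Let $J\subset(T_0,\infty)$ be a compact interval whose interior meets $(T_0,4\pi)$. Choose $R_0$ so that $u_T$ is uniformly small for $x<-R_0$ and $T\in J$. There, define a small number $z(T,x)$ by requiring that $\cF(z,\omega t,m)$ and $u_T(t,x)$ have the same first Fourier coefficient in $t$. By Lemma \ref{Lan}(i) and the implicit function theorem, $z$ is real-analytic.

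For $T<4\pi$, Lemma \ref{Ltail}(b) shows that
$$u_T(t,x)=\cF(z(T,x),\omega t,m),\qquad z_x=mz$$
near $x=-\infty$. By analyticity, first in $x$ and then in $T$, these identities hold for all $x<-R_0$ and $T\in J$. The same argument applies at $+\infty$. So every $u_T$ is $O(e^{-m|x|})$, and we are in case (i).

\emph{Step 2. The axes are bounded.}
By Lemma \ref{Ltail}(a), we may normalize the $u_j$. Since $G\ge0$, $K$ is a kink. Half of the energy lies in $x\le x_j$, and $\frac12u_x^2+G(u)\ge\sqrt{2G(u)}\,|u_x|$. So the energy bound gives $\varepsilon>0$ with the following property.

\smallskip
\noindent $(*)$\quad\emph{There are no $j$, $t$ and $x'<x''\le x_j$ with $u_j(t,x')>a-\varepsilon$ and $u_j(t,x'')<\varepsilon$.}
\smallskip

By \eqref{two}, there are $t_0>0$ and $x'<-R$ such that $u_j(t_0,x')>a-\varepsilon$ for large $j$. So $(*)$ gives $u_j(t_0,\cdot)\ge\varepsilon$ on $[-R,x_j]$. In particular, $u_j$ is not odd about $x_j$, so it is even. Moreover, since $u_j(0,\cdot)=0$,
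$$\varepsilon^2(x_j+R)\le\|u_j(t_0,\cdot)\|_{L^2}^2\le2t_0^2E(u_j).$$
Hence $(x_j)$ is bounded.

\emph{Step 3. We have $\mu<2$.}
Suppose that $\mu\ge2$. Let $t_k\to\infty$ and $X_k=(2/\mu-1)\log t_k\le0$. Put
$$v_k(t,x)=u_{j(k)}(t_k+t,X_k+x),$$
where $j(k)\to\infty$ so fast that the term $o_j(1)$ in \eqref{two} tends to zero on bounded sets of $(t,x)$. On such sets, $\xi\to\infty$ and $\zeta\to e^{\mu x}$. By \eqref{two}, \eqref{Psi} and \eqref{c0}, there are $\xi_1$ and $R_2$ such that
\begin{equation}\label{anti}
\limsup_k\big|\partial_x^i\big(v_k-K(\xi_1-x)\big)\big|\le Ce^{2\mu x},\qquad i=0,1,
\end{equation}
locally uniformly in $t\in\R$ and $x\le-R_2$, with a fixed constant $C$.

The energy bound makes $(v_k)$ equicontinuous on $\R^2$. Let $v$ be a locally uniform limit, and put $z=v-K(\xi_1-x)$. We pass to the limit in d'Alembert's formula on truncated cones, and then move the base to $-\infty$ using \eqref{anti}. This gives
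$$z=\cI\big(g(v)-g(K(\xi_1-x))\big).$$
Since $z=O(e^{2\mu x})$ and $g'(a)=\mu^2<(2\mu)^2$, the principle (U) gives $v=K(\xi_1-x)$.

The function $v_k$ is even about $x_{j(k)}-X_k\ge-R$, whereas $v$ is strictly decreasing. So these axes tend to $+\infty$. As $v$ decreases from $a$ to $0$, this contradicts $(*)$. Hence $\mu<2$, and Proposition \ref{Pcore} completes the proof.\qed

\section{Proof of Theorem \ref{T3}}

Cut off $g-\sin$ outside $[-7.5,7.5]$. For small $\delta$, the new $g$ is smooth and odd, is analytic on $(-7.5,7.5)$, and satisfies
$$|g'|\le2,\qquad|g(u)-\sin u|\le C\delta|u|^3\qquad\text{on }\R .$$
The given breathers still solve the equation, and every $U_\omega$ exists on $\R^2$. For the sine, the corresponding solution is
$$S_\omega(t,x)=B_T(t,x-\bar x_\omega),\qquad\bar x_\omega=m^{-1}\log(8m).$$
Fix $m_*\in(0,\frac12)$ smaller than all the values of $m$ with $T\in J$. The constants below do not depend on $g$ or on $m\in[m_*,1)$.

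\emph{Step 1. Comparison with the sine-Gordon solution.}
We claim that for each fixed $X$ and small $\delta$, the difference $z=U_\omega-S_\omega$ satisfies
\begin{equation}\label{close}
|z|+|z_x|\le C_X\delta\qquad\text{on }\mathcal C(0,X).
\end{equation}
Let $m\ge\frac12$. Then $|S_\omega|\le Ce^{2x/5}$ on the cone, and $|z|\le\cI(|z|+C\delta|U_\omega|^3)$. Let $\kappa(x)$ be the supremum of $e^{-6x'/5}|z|$ over the part $x'\le x$ of the cone. It is continuous, tends to $0$ at $-\infty$, and satisfies
$$\kappa\le\tfrac{25}{36}\kappa+C\delta(1+\kappa^3).$$
So $\kappa\le C\delta$. For $m_*\le m\le\frac12$, we subtract the two equations \eqref{tail} and apply Gronwall's inequality, which gives $|z|\le C\delta e^{3mx}$. In both cases, the bound on $z_x$ follows from $z=\cI Pz$.

\emph{Step 2. Continuation of the symmetry in the period.}
By \eqref{close}, the equation
$$U_\omega(1,x+1)=U_\omega(1,x-1)$$
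has exactly one root $x_0(\omega)$ with $|x_0(\omega)-\bar x_\omega|\le\frac12$, and this root is simple. By Lemma \ref{Lan}(ii), it is analytic in $\omega$.

Let $u$ be one of the given breathers. By Lemma \ref{Ltail}(b), it is a translate of $\pm U_\omega$, and it is even or odd about its axis. Since it is uniformly close to $B_T$, it is even and its axis is close to $0$. Comparing with \eqref{close}, we see that the axis of $U_\omega$ is close to $\bar x_\omega$, so it equals $x_0(\omega)$. Thus
\begin{equation}\label{neu}
\partial_xU_\omega(t,x_0(\omega))=0,\qquad|t|\le1,
\end{equation}
holds for infinitely many $T\in J$. By analyticity in $\omega$, it holds for all $m\in[m_*,1)$.

\emph{Step 3. Continuation of the symmetry in time.}
Let $\omega$ be small. Since $|g'|\le2$, we have $|K|+|K'|\le Ce^{\sqrt2\,\xi}$ for $\xi\ge0$, and hence $|\phi_0''(q)|\le C\langle q\rangle^{-1/2}$. So Lemma \ref{Lcone} applies with $v=\phi_0(q)$, $n=1$, $\lambda=\frac32$ and $\ell=2$. It gives
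\begin{equation}\label{zero}
|U_\omega-\phi_0(q)|+|\partial_x(U_\omega-\phi_0(q))|\le CY\le\tfrac14\qquad\text{on }\{Y\le\delta_1\},
\end{equation}
with $C$ and $\delta_1$ independent of $g$.

At the points with $x\le x_0(\omega)$ and $Y>\delta_1$, both $x$ and $s(t)$ are bounded. Up to translations in $t$ by $T/2$, these points lie in a fixed cone, where $|U_\omega|<7$ by \eqref{close}. Consequently
\begin{equation}\label{range}
|U_\omega|<7.5\qquad\text{wherever }x\le x_0(\omega)\text{ and }|\phi_0(q)|\le7 .
\end{equation}

Suppose that $K$ reaches the value $7$, for the first time at $\xi_1$. As $\delta\to0$, $K$ converges locally uniformly to the sine-Gordon kink, so $\xi_1$ is large. For small $\omega$, choose $t_1\in(0,T/4)$ with $q(t_1,x_0(\omega))=e^{\xi_1}$. Since $|s'|\le1$ and $s(t_1)$ is large, we have $|q|\le e^{\xi_1}$ on the cones $\mathcal C(t,x_0(\omega))$ with $|t|\le t_1$. By \eqref{range} and Lemma \ref{Lan}(ii), the identity \eqref{neu} extends to $|t|\le t_1$. Then \eqref{zero} at $(t_1,x_0(\omega))$ gives $mK'(\xi_1)\le\frac14$. But $K'(\xi_1)=\sqrt{2G(7)}>\frac12$, a contradiction.

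Hence $0<K<7$ on $\R$. By \eqref{range}, the identity \eqref{neu} then extends to all $t$. By uniqueness for the Cauchy problem in $x$, $U_\omega$ is even about $x_0(\omega)$. So for all small $\omega$, $U_\omega$ is a normalized breather with bounded axis. Proposition \ref{Pcore} gives $g(u)=\beta^{-1}\sin\beta u$ near $u=0$. By analyticity, the original $g$ satisfies this identity on $(-8,8)$.\qed

\end{document}
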